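\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lined,boxed,ruled,algo2e]{algorithm2e}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title{Optimal Query Complexity of Convex Optimization\\ with Membership Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the number of membership and evaluation queries needed to minimize a convex function over a convex body in $\R^n$ to high accuracy. Let $\eps$ be the relative error and $r,R$ the given inner and outer radii. We give a randomized algorithm that makes $O(n^2\log\frac{nR}{\eps r})$ queries. We prove that this is optimal up to a constant factor, even for linear functions, whenever $\frac{R}{\eps r}\ge n^{1/2+\theta}$ for a fixed $\theta>0$. The exponent $1/2$ is best possible. With an extra factor of $\log n$ in the number of queries, the algorithm runs in polynomial time.
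\end{abstract}

\section{Introduction}

Suppose that a convex body $K\subseteq\R^n$ is given by a \emph{membership oracle}, along with a point $x_0$ and radii such that $B(x_0,r)\subseteq K\subseteq B(x_0,R)$, and that a continuous convex function $f$ is given by an \emph{evaluation oracle}. We seek an \emph{$\eps$-solution}: a point $z$ within distance $\eps r$ of $K$ with
\[
f(z)\le\min_K f+\eps\,(\max_K f-\min_K f).
\]
Throughout, $n\ge2$, $0<\eps<1$, $\kappa=R/r$ and $\Lambda=\kappa/\eps$.

Polynomially many queries suffice by the ellipsoid method \cite{GLS}, and $\tilde O(n^{4.5})$ by simulated annealing \cite{KV,LV06}. Lee, Sidford and Vempala \cite{LSV} reduced the number to $O(n^2\log^{O(1)}(n\Lambda))$, with $O(n^3\log^{O(1)}(n\Lambda))$ arithmetic operations. For linear $f$ their bound is $O(n^2\log^2(n\Lambda))$: a cutting plane method makes $O(n\log(n\Lambda))$ cuts, and each cut costs $O(n\log(n\Lambda))$ queries. Recently, Vempala \cite{Vem} proved a lower bound of $\Omega(n^2/\log^2 n)$, which holds for $\kappa=O(n^{3/2})$ and even for estimating the optimal value. These bounds differ by a factor of $\log^4 n$ when $\Lambda$ is polynomial in $n$, and the gap grows with $\Lambda$.

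Our main result closes the gap, by improving both bounds.

\begin{thm}\label{thm:upper}
There is a randomized algorithm that, with probability at least $2/3$, finds an $\eps$-solution $z\in K$ using $O(n^2\log(n\Lambda))$ membership and evaluation queries. There is also one that uses $O(n^2\log n\cdot\log(n\Lambda))$ queries and $n^{O(1)}\log(n\Lambda)$ arithmetic operations.
\end{thm}

\begin{thm}\label{thm:lower}
Let $\kappa\ge8$ and $\eps\le1/10$, and let $n$ and $\Lambda$ exceed a large absolute constant. Suppose a randomized algorithm makes at most $T$ membership queries and, for every $K$ and every explicitly given linear $f$, finds an $\eps$-solution with probability at least $2/3$. Then:
\begin{enumerate}
\item For each fixed $\theta>0$, if $\Lambda\ge n^{1/2+\theta}$ and $n\ge n_0(\theta)$, then $T=\Omega_\theta(n^2\log\Lambda)$.
\item In all cases, $T=\Omega\big(n^2\log(1+\Lambda^2/n)/\log n\big)$.
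\end{enumerate}
\end{thm}

So the query complexity is $\Theta(n^2\log\frac{R}{\eps r})$ for all $\Lambda\ge n^{1/2+\theta}$. The first lower bound fails at $\theta=0$, because $O(n\Lambda^2)$ queries always suffice for linear $f$ (Theorem~\ref{thm:low}). For $\Lambda\le\sqrt n$ this matches the second lower bound up to a factor of $\log n$.

Protasov \cite{Pro} showed that over a \emph{known} body, $O(n^2\log n\log(1/\eps))$ evaluations suffice deterministically. Nearly quadratic lower bounds for that problem appear in \cite{Ker,ZZQL}. A known body can be put in a position with $\kappa\le n$, so for randomized algorithms Theorem~\ref{thm:upper} replaces Protasov's product of logarithms by their sum. We stress that the first algorithm of Theorem~\ref{thm:upper} is not claimed to run in polynomial time, and that the second does not retain the $n^3$ dependence of the arithmetic bound in \cite{LSV}. We do not know whether the optimal number of queries can be attained in polynomial time.

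The optimal algorithm makes $O(n\log(n\Lambda))$ cuts, so on average it can afford only $O(1)$ bits for each coordinate of a cut. We first show that such a bit costs one membership query (Section~\ref{sec:thr}). The central step is a way to round a sequence of cuts, using that many bits, with small relative error at every fixed point (Section~\ref{sec:quant}). We then give a cutting plane method that tolerates such errors (Section~\ref{sec:opt}). The lower bound is proved in Section~\ref{sec:lower}.

\section{Preliminaries}

We write $\norm\cdot$ for the Euclidean or operator norm and $B=B(0,1)$. The letter $C$ denotes an absolute constant whose value may change; constants with subscripts are fixed. Membership and evaluation oracles are exact, and arithmetic is over the reals. For a probability measure $\pi$, let $\norm s_\pi=(\E_\pi s^2)^{1/2}$.

\subsection{Threshold Oracles}

\begin{defn}[Threshold Oracle]
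A threshold oracle for a vector $g$ with \emph{tolerance} $\xi$ takes a vector $u$ and a number $b$ and says whether $\ip gu\le b$. Its answer must be correct whenever $|\ip gu-b|>\xi\norm u$. The oracle is \emph{exact} if it is always correct.
\end{defn}

To \emph{round a number at spacing $\delta$} is to replace it by the nearest point of $\delta(\Z+\omega)$, for a fresh uniform $\omega\in[0,1]$. This is subtractive dithering, and the error is uniform on $[-\delta/2,\delta/2]$.

\subsection{Facts from Geometry and Probability}

\begin{fact}[Borell's lemma, see {\cite[Ch.~2]{BGVV}}; and \cite{KLS}]\label{fact:lc}
There is $c_0\in(0,1)$ such that for every logconcave density $\pi$ on $\R^n$ and every affine $s\ne0$, we have $\E_\pi|s|\ge c_0\norm s_\pi$ and $\E_\pi\exp(c_0|s|/\norm s_\pi)\le2$. If $\pi$ is uniform on a convex body $S$, then $\max_S|s|\le(n+1)\norm s_\pi$.
\end{fact}

\begin{fact}[John, see \cite{Ball}]\label{fact:john}
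If $B$ is the minimum volume ellipsoid containing a symmetric convex body $\Omega\subset\R^d$, then $B\subseteq\sqrt d\,\Omega$, and $I/d$ is a convex combination of matrices $vv^T$ with $v\in\Omega$.
\end{fact}

\begin{fact}[\cite{BC}]\label{fact:bc}
Let $\mathcal M(X)$ be the essential supremum of the density of $X$. For independent random vectors in $\R^d$, $\mathcal M(\sum_jX_j)^{-2/d}\ge e^{-1}\sum_j\mathcal M(X_j)^{-2/d}$.
\end{fact}

Given a list of closed halfspaces, the \emph{pattern} of a point is the set of indices of those that do not contain it. The \emph{depth} of the point is the size of its pattern.

\begin{fact}[see {\cite[Ch.~6]{Mat}}]\label{fact:pat}
With respect to $T$ halfspaces, the points of a $k$-dimensional flat have at most $\sum_{i\le k}\binom Ti\le(T+1)^k$ patterns. The sum is at most $(eT/k)^k$ if $T\ge k\ge1$.
\end{fact}

\section{From Membership to Thresholds}\label{sec:thr}

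In this section, we obtain threshold access to a separating hyperplane. Like \cite{LSV}, we use the fact that a convex function is nearly linear around a random point; the argument by second differences follows \cite{AGGW}. The additional observation is that one binary search serves all later queries.

Fix $M=C_0n^6$ and an inverse power $\xi\le M^{-20}$ of $M$. The constant $C_0$ and the exponent of $\xi$ are chosen in Section~\ref{sec:opt}.

\begin{lem}\label{lem:thr}
Let $L$ be a convex body with $B\subseteq L\subseteq MB$, and let $p\in2MB\setminus L$. With $O(\log M)$ membership queries to $L$, we can set up an oracle for a random vector $g$ such that
\[
\tfrac1{4M}\le\norm g\le1\qquad\text{and}\qquad\ip g{y-p}\le\xi\ \text{ for all }y\in L.
\]
Each call costs at most one membership query. With probability at least $1-\xi$, the oracle is a threshold oracle for $g$ with tolerance $\xi$.
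\end{lem}

\begin{proof}
The gauge $\phi(x)=\inf\{t>0:x\in tL\}$ is convex and $1$-Lipschitz, and one membership query compares $\phi(x)$ with a given number. Let $\rho=\xi/(2\sqrt n)$, draw $q$ uniformly from $p+[-\rho,\rho]^n$, and let $g$ be a subgradient of $\phi$ at $q$. By homogeneity, $\ip gq=\phi(q)$ and $\ip gy\le\phi(y)\le1$ on $L$. Since $\norm{p-q}\le\xi/2$, we have $\ip gp\ge\phi(p)-\xi\ge1-\xi$. This gives both properties of $g$.

Let $h=\rho\xi^2/(2n^{3/2})$, $h'=h/\sqrt n$ and $\Gamma=\sum_i[\phi(q+he_i)+\phi(q-he_i)-2\phi(q)]$. For a $1$-Lipschitz $\psi:\R\to\R$, put $\chi(t)=\psi(t)-\psi(t-h)$. Then
\[
\int_{-\rho}^\rho[\psi(t+h)+\psi(t-h)-2\psi(t)]\,dt=\int_0^h[\chi(\rho+t)-\chi(-\rho+t)]\,dt\le2h^2.
\]
Hence $\E\Gamma\le nh^2/\rho=h'\xi^2/2$. As $\Gamma\ge0$, we have $\Gamma\le h'\xi/2$ with probability at least $1-\xi$.

The function $v\mapsto\phi(q+v)-\phi(q)-\ip gv$ is convex and nonnegative. It is at most $\Gamma$ at the points $\pm he_i$, and therefore on $h'B$. By binary search, find $\hat\phi$ within $h'\xi/2$ of $\phi(q)$. For every unit $u$, the number $(\phi(q+h'u)-\hat\phi)/h'$ is then within $\xi$ of $\ip gu$. We answer $(u,b)$ by testing whether $\phi(q+h'u)\le\hat\phi+h'b$.
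\end{proof}

\begin{lem}\label{lem:scale}
Let $\frac1{4M}\le\norm g\le1$ and $M^{-8}I\preceq\Sigma\preceq M^2I$. With $O(\log^2M)=O(n)$ calls to a threshold oracle for $g$ with tolerance $\xi$, we can find $\lambda$ such that $1.2\le\lambda\norm{\Sigma^{1/2}g}\le1.8$ with probability at least $1-1/M$. In that case $\lambda\le8M^5$.
\end{lem}

\begin{proof}
Draw $O(\log M)$ standard Gaussian vectors $v_j$. With probability at least $1-1/M$, all have norm at most $M$, and the root mean square of the numbers $\ip g{\Sigma^{1/2}v_j}$ is within $10\%$ of $\norm{\Sigma^{1/2}g}\ge M^{-5}/4$. Binary search finds each number to within $2\xi M^2$. Let $\lambda$ be $1.5$ divided by the resulting estimate.
\end{proof}

\section{From Thresholds to Approximate Cuts}\label{sec:quant}

Here we consider the following online problem, with $d\ge2$, $0<\delta\le1/2$ and $H\ge1$. In round $t$, an adversary who has seen the entire past either stops or chooses a hidden vector $a_t\in\R^d$ and a public matrix $Q_t$ with
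\[
\norm{a_t}\le H,\qquad0\preceq Q_t\preceq2I,\qquad a_t^TQ_ta_t\le4.
\]
We query an exact threshold oracle for $a_t$ and output an estimate $\tilde a_t$. The number $\sigma$ of rounds is at most $T$.

We want $\sum_t|\ip{\tilde a_t-a_t}y|$ to be small compared with $\sum_t|\ip{a_t}y|$, for an unknown $y$. Algorithm~\ref{alg:quant} keeps a discounted version $N$ of the latter sum and rounds in the coordinates of an ellipsoid enclosing a ball of $N$. A single round can cost far more than $d$ queries. We show that an expensive round always causes a proportionate drop in a potential.

For a norm $N$ on $\R^d$, let $\mathcal E(N)=UB$ be the minimum volume ellipsoid containing $\{y:N(y)\le d\}$, and let $V(N)=|\det U|$. Note that
\begin{equation}\label{eq:U}
\norm{U^{-1}y}\le N(y)/d\quad\text{for all }y.
\end{equation}
Writing $y_1,\dots,y_d$ for the columns of $Y\in\R^{d\times d}$, define
\begin{gather*}
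Z_k(N)=\int|\det Y|^ke^{-\sum_iN(y_i)}\,dY,\qquad\Psi(N)=\ln\big(V(N)Z_d(N)\big),\\
q_N(a)=\frac1{Z_d(N)}\int|\det Y|^de^{-\sum_iN(y_i)}\cdot2^{-d}|\det Y|\,e^{-\sum_i|\ip a{y_i}|}\,dY.
\end{gather*}
For invertible $Y$, the function $a\mapsto2^{-d}|\det Y|e^{-\norm{Y^Ta}_1}$ is a probability density. So $q_N$ is a positive probability density.

\begin{algorithm2e}[t]
\caption{$\mathtt{Quantize}$ (round $t$; initially $N_1=\norm\cdot_1$)}\label{alg:quant}
Choose $U=(u_1,\dots,u_d)$ with $UB=\mathcal E(N_t)$ and $Q_t=\sum_i\mu_i^2u_iu_i^T$, $\mu_i\ge0$. Write $b=U^Ta_t$.

Let $\hat b_i$ be $b_i$ rounded at spacing $\delta$. Find $\hat b$ by Lemma~\ref{lem:search}, with the density $q_{N_t}$.

\For{$i=1,\dots,d$}{
If $\mu_i\sqrt d\le1$, set $\tilde b_i=\hat b_i$.

Otherwise let $\tilde b_i$ be $b_i$ rounded at spacing $\delta/(\mu_i\sqrt d)$. Find it by walking along the grid from $0$.
}
Set $\hat a_t=U^{-T}\hat b$, \ $N_t'(y)=(1+\frac1d)N_t(y)+|\ip{\hat a_t}y|$, \ and $N_{t+1}=\frac{d-1}{d+1}N_t'$.

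\textbf{Output:} $\tilde a_t=U^{-T}\tilde b$.
\end{algorithm2e}

The matrix $U$ in the first line exists, since multiplying $U$ on the right by an orthogonal matrix can diagonalize $U^{-1}Q_tU^{-T}$.

\subsection{The Cost of One Round}

Once the shifts are drawn, the vectors $a$ that give the same $\hat b$ form a \emph{cell} $\hat a+U^{-T}[-\frac\delta2,\frac\delta2]^d$. We locate the cell with the alphabetic code of Gilbert and Moore \cite{GM}.

\begin{lem}\label{lem:search}
For any positive probability density $q$, the cell $P$ containing $a_t$ can be found with at most $\log_2(1/q(P))+2d$ queries, each comparing some $b_i$ with a cell boundary.
\end{lem}

\begin{proof}
Let $p$ be a positive distribution on $\Z$, and let $F(k)=\sum_{j<k}p(j)+p(k)/2$. For an unknown integer $k$, comparing $F(k)$ with a number in $(0,1)$ amounts to comparing $k$ with an integer. All other values of $F$ are more than $p(k)/2$ away from $F(k)$. So bisection on $F(k)$ identifies $k$ within $\log_2(1/p(k))+2$ steps. Apply this to the $d$ indices of the cell in turn, with $p$ the conditional law under $q$ of the next index given the previous ones.
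\end{proof}

\begin{lem}\label{lem:det}
For every norm $N$, we have $Z_{d+1}(N)\ge e^{-2d}\,V(N)Z_d(N)$.
\end{lem}

\begin{proof}
We first find $Y^*$ with $N(y_i^*)\le d$ for all $i$ and $|\det Y^*|\ge e^{-d/2}V(N)$, by the Dvoretzky--Rogers argument. In coordinates where $U=I$, Fact~\ref{fact:john} shows that for any $k$-dimensional subspace, some point of $\{N\le d\}$ is at squared distance at least $(d-k)/d$ from it. Choosing the columns greedily gives a squared determinant of at least $d!/d^d\ge e^{-d}$.

Now let $Y$ have independent columns with density proportional to $e^{-N}$. They have mean zero, so $\E\det(Y+Y^*)=\det Y^*$ by multilinearity. Translating the integral by $Y^*$, and using the triangle inequality and Jensen's inequality,
\[
Z_d/Z_0\ge e^{-d^2}\,\E|\det(Y+Y^*)|^d\ge e^{-d^2}|\det Y^*|^d.
\]
Finally, H\"older's inequality gives $Z_{d+1}/Z_d\ge(Z_d/Z_0)^{1/d}$.
\end{proof}

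\begin{lem}\label{lem:cost}
The cell $P$ containing $a_t$ satisfies $\ln(1/q_{N_t}(P))\le d\ln(2e^2/\delta)+\Psi(N_t)-\Psi(N_t')$.
\end{lem}

\begin{proof}
The cell has center $\hat a_t$ and volume $\delta^d/V(N_t)$. For $a$ uniform in $P$, \eqref{eq:U} gives
\[
\E_a|\ip ay|\le|\ip{\hat a_t}y|+\delta\norm{U^{-1}y}\le N_t'(y)-N_t(y).
\]
Apply Jensen's inequality to the last exponential in the definition of $q_{N_t}$, and then Lemma~\ref{lem:det}:
\[
q_{N_t}(P)\ge\frac{\delta^d}{V(N_t)}\cdot\frac{2^{-d}Z_{d+1}(N_t')}{Z_d(N_t)}\ge\Big(\frac\delta{2e^2}\Big)^d\,\frac{V(N_t')Z_d(N_t')}{V(N_t)Z_d(N_t)}.\qedhere
\]
\end{proof}

\subsection{Total Error and Total Cost}

\begin{thm}\label{thm:quant}
Algorithm~\ref{alg:quant} has the following properties.
\begin{enumerate}
\item In every round, $(\tilde a_t-a_t)^TQ_t(\tilde a_t-a_t)\le\delta^2$.
\item For every fixed $y$, \ $\E\sum_{t\le\sigma}|\ip{\tilde a_t-a_t}y|\le2\delta\big(\norm y_1+\E\sum_{t\le\sigma}|\ip{a_t}y|\big)$.
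\item The expected total number of queries is $O(dT/\delta+d^2\log(dTH))$.
\item For any $\xi'>0$, except with probability $4Td^{5/2}4^{T/d}\xi'/\delta$, every query $(u,b)$ in every round $t$ satisfies $|\ip{a_t}u-b|>\xi'\norm u$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), the left side is $\sum_i\mu_i^2(\tilde b_i-b_i)^2$, and each term is at most $\delta^2/d$.

For (2), condition on the past and on $a_t,Q_t$. The errors $\tilde b_i-b_i$ are independent, have mean zero, and are at most $\delta$ in absolute value. By \eqref{eq:U}, the conditional expectation of $|\ip{\tilde a_t-a_t}y|=|\ip{\tilde b-b}{U^{-1}y}|$ is at most $\delta N_t(y)/d$. The same holds for $\hat a_t$. Also,
\[
N_{t+1}(y)\le(1-\tfrac1d)N_t(y)+|\ip{a_t}y|+|\ip{\hat a_t-a_t}y|.
\]
Summing over $t\le\sigma$ and taking expectations,
\begin{equation}\label{eq:sumN}
\E N_{\sigma+1}(y)+(1-\delta)\,\E\sum_{t\le\sigma}\frac{N_t(y)}d\le\norm y_1+\E\sum_{t\le\sigma}|\ip{a_t}y|.
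\end{equation}
Since $\delta\le1/2$, this proves (2).

For (3), the walks in one round cost $O(d+\sqrt d\sum_i\mu_i|b_i|/\delta)=O(d/\delta)$, because $\sum_i\mu_i^2b_i^2\le4$. The potential $\Psi$ is nonincreasing in $N$, and $\Psi(sN)=\Psi(N)-(2d^2+d)\ln s$ for $s>0$. In particular $\Psi(N_{t+1})=\Psi(N_t')+O(d)$. By Lemmas~\ref{lem:search} and \ref{lem:cost}, the total cost is at most
\[
O(dT/\delta)+\big(\Psi(N_1)-\Psi(N_{\sigma+1})\big)/\ln2.
\]
With $\Gamma=\sum_iN_{\sigma+1}(e_i)$ we have $N_{\sigma+1}\le\Gamma N_1$, so $\Psi(N_1)-\Psi(N_{\sigma+1})\le(2d^2+d)\ln\Gamma$. By \eqref{eq:sumN}, $\E\Gamma\le d(1+TH)$, and (3) follows from Jensen's inequality.

For (4), we have $N_t\ge(1-1/d)^TN_1\ge4^{-T/d}\norm\cdot$. So $\norm{u_i}\le d^{3/2}4^{T/d}$ by Fact~\ref{fact:john}. Also $\mu_i\norm{u_i}\le\sqrt2$, since $Q_t\preceq2I$. Hence, for each of the at most $2dT$ grids, the ratio of $\norm{u_i}$ to the spacing is at most $d^{3/2}4^{T/d}/\delta$. The probability that the random shift puts a boundary within $\xi'\norm{u_i}$ of $b_i$ is at most $2\xi'$ times this ratio.
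\end{proof}

\section{From Approximate Cuts to Optimization}\label{sec:opt}

We proceed in two steps. Section~\ref{sec:local} treats bodies and accuracies that are polynomially bounded in $n$. Section~\ref{sec:general} reduces the general problem to a sequence of these, so that no binary search is longer than $O(\log n)$.

\subsection{Optimization to Polynomial Accuracy}\label{sec:local}

Algorithm~\ref{alg:loc} is the center of gravity method (see \cite{BV}), with exponential weights in place of hard cuts. It uses the convex loss
\[
\ell(u)=\alpha(2u+|u|)=4\alpha\max(u,0)-\alpha|u|.
\]
A point on the correct side of a cut gains weight according to its distance from the cut. This gain pays for the relative errors in Theorem~\ref{thm:quant}. We set $\delta=c_0/100$, let $\alpha>0$ be a small absolute constant, and set $T=\lceil10^4n\ln M/(\alpha c_0)\rceil$. We write $\bar y=(y/M,1)\in\R^d$, where $d=n+1$.

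\begin{algorithm2e}[t]
\caption{$\mathtt{Localize}(L,c)$}\label{alg:loc}
\textbf{Require:} $B\subseteq L\subseteq MB$ and $\norm c=1$. Let $\pi_1$ be uniform on $MB$.

\For{$t=1,\dots,T$}{
Let $x_t,\Sigma_t$ be the mean and covariance of $\pi_t$. Stop unless $\Sigma_t\succeq M^{-8}I$.

Query the $2n$ points $x_t\pm\delta\Sigma_t^{1/2}e_i$.

If all lie in $L$, call the round \emph{interior}, and set $E_t=\frac\delta{\sqrt n}\Sigma_t^{1/2}B$ and $g=c$.

Otherwise apply Lemma~\ref{lem:thr} to one that does not, to get an oracle for $g$.

Find $\lambda$ by Lemma~\ref{lem:scale}. Define $s_t$ and $a_t$ by $s_t(y)=\lambda\ip g{y-x_t}=\ip{a_t}{\bar y}$.

Run round $t$ of $\mathtt{Quantize}$ with $Q_t=\E_{\pi_t}\bar y\bar y^T$, and set $\tilde s_t(y)=\ip{\tilde a_t}{\bar y}$.

Set $\pi_{t+1}\propto\pi_t\,e^{-\ell(\tilde s_t)}$.
}
\textbf{Output:} the pairs $(x_t,E_t)$ of the interior rounds.
\end{algorithm2e}

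Every $\pi_t$ is logconcave. Every output pair satisfies $x_t+E_t\subseteq L$ and $E_t\supseteq M^{-5}B$, whatever the random choices.

\begin{lem}\label{lem:loc}
With probability at least $0.99$, $\mathtt{Localize}(L,c)$ makes $O(n^2\log M)$ membership and threshold queries, and
\begin{enumerate}
\item there is an interior round, and the first one satisfies $L\subseteq x_t+\frac12\sqrt M\,E_t$;
\item some interior round satisfies $\ip c{x_t}\le\min_{y\in L}\ip cy+1/M$.
\end{enumerate}
\end{lem}

\begin{proof}
We analyze an ideal run. In it the queries of $\mathtt{Quantize}$ are answered exactly, and the run stops before calling $\mathtt{Quantize}$ if Lemma~\ref{lem:thr} or Lemma~\ref{lem:scale} has failed. Such a failure has probability at most $2T/M\le10^{-3}$ for large $C_0$. Theorem~\ref{thm:quant} applies to the ideal run with $H=16M^6$.

Since $\ip{a_t}{(v,v_0)}=\ip g{\lambda(Mv-v_0x_t)}$, the actual oracle for $g$ gives one for $a_t$ with tolerance $16M^6\xi$. We have $4^{T/d}=M^{O(1)}$. So by Theorem~\ref{thm:quant}(4), we can choose $\xi=M^{-O(1)}$ such that the actual and ideal answers differ with probability at most $10^{-3}$. By Theorem~\ref{thm:quant}(3) and Markov's inequality, the ideal run makes $O(n^2\log M)$ queries except with probability $10^{-3}$.

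For (1), let $S=L$ and call the first interior round the \emph{target}. For (2), let $S=(1-M^{-3})y^*+M^{-3}B$, where $y^*$ minimizes $\ip cy$ over $L$, and let the target be the first round satisfying (2). In each case stop the ideal run at the target, before it cuts, and let $\sigma$ be the number of cuts made. Every cut made satisfies
\begin{equation}\label{eq:cut}
1\le\norm{s_t}_{\pi_t}\le2,\qquad|\E_{\pi_t}s_t|\le\delta,\qquad\norm{\tilde s_t-s_t}_{\pi_t}\le\delta,\qquad s_t\le3\delta\text{ on }S.
\end{equation}
The mean is in fact zero, and the third bound is Theorem~\ref{thm:quant}(1). For the last bound, a cut from a point $p\notin L$ has $s_t\le\lambda\xi+\lambda\ip g{p-x_t}\le3\delta$ on $L$. A cut with $g=c$ occurs only in case (2), and then $\ip c{x_t}>\ip c{y^*}+1/M\ge\max_{y\in S}\ip cy$.

The loss $\ell$ is $3\alpha$-Lipschitz. By \eqref{eq:cut}, Fact~\ref{fact:lc} and $e^{-u}\le1-u+u^2e^{|u|}$, for small $\alpha$ we have
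\[
\ln\E_{\pi_t}e^{-\ell(\tilde s_t)}\le-\E_{\pi_t}\ell(\tilde s_t)+C\alpha^2\le-\alpha(c_0-5\delta)+C\alpha^2.
\]
On $S$ we have $\ell(\tilde s_t)\le12\alpha\delta-\alpha|s_t|+3\alpha|\tilde s_t-s_t|$. Let $\nu$ be uniform on $S$, and let $\KL_t\ge0$ be its relative entropy with respect to $\pi_t$. For small $\alpha$,
\[
\KL_{t+1}-\KL_t=\E_\nu\ell(\tilde s_t)+\ln\E_{\pi_t}e^{-\ell(\tilde s_t)}\le-\frac{\alpha c_0}2+\alpha\,\E_\nu\big(3|\tilde s_t-s_t|-|s_t|\big).
\]
By Theorem~\ref{thm:quant}(2), the last terms have expected sum at most $6\alpha\delta\,\E_\nu\norm{\bar y}_1\le n$. Since $S$ contains a ball of radius $M^{-3}$, we have $\KL_1\le4n\ln M$. Therefore
\[
\E\big[\KL_{\sigma+1}+\tfrac{\alpha c_0}2\sigma\big]\le5n\ln M.
\]
Except with probability $10^{-3}$, it follows that $\sigma<T$ and $\KL_{\sigma+1}\le5000\,n\ln M$.

Assume this, and let $t=\sigma+1$. Apply the inequality $\E_\nu F\le\KL_t+\ln\E_{\pi_t}e^F$ to $F=c_0|s|/\norm s_{\pi_t}$. With Fact~\ref{fact:lc}, this gives $\max_S|s|\le(n+1)c_0^{-2}(\KL_t+1)\norm s_{\pi_t}$ for every affine $s$. Taking $s=\ip u{\cdot-x_t}$ for all $u$,
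\[
S\subseteq x_t+(C_1n^2\ln M)\,\Sigma_t^{1/2}B,
\]
where $C_1$ does not depend on $C_0$. Choose $C_0$ so large that $C_1n^2\ln M\le\delta\sqrt M/(2\sqrt n)$. As $S$ contains a ball of radius $M^{-3}$, the inclusion forces $\Sigma_t\succeq M^{-8}I$. So, barring a failure of Lemma~\ref{lem:thr} or \ref{lem:scale}, the run stopped because it reached the target. In case (1) the inclusion is the one claimed. The failure probabilities sum to less than $0.01$.
\end{proof}

From now on, we halt $\mathtt{Localize}$ when it exceeds this query bound and return the pairs found so far.

\begin{lem}\label{lem:poly}
Conclusions (1) and (2) of Lemma~\ref{lem:loc} can also be obtained, with probability $0.99$, using $O(n^2\log^2M)$ queries and $n^{O(1)}$ arithmetic operations.
\end{lem}

\begin{proof}
Replace $\mathtt{Quantize}$ by a binary search for each coordinate of $a_t$. With $O(n\log M)$ queries per round, this gives $|\tilde s_t-s_t|\le\delta/T$ on $MB$, which serves in place of Theorem~\ref{thm:quant}(1) and (2). The density $\pi_t$ is supported on $MB$, and its logarithm is an explicit concave $n^{O(1)}$-Lipschitz function. Logconcave sampling \cite{LV07} therefore gives, in time $n^{O(1)}$ and with probability $1-1/M$, an empirical mean within $\delta/4$ standard deviations of the true mean in every direction, and an empirical covariance within a factor $1\pm\delta$ of the true one. Use these as $x_t$ and $\Sigma_t$. Then \eqref{eq:cut} still holds, and the rest of the proof changes only in the value of $C_1$.
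\end{proof}

\subsection{Optimization to Arbitrary Accuracy}\label{sec:general}

\begin{lem}\label{lem:linear}
Let $B\subseteq K\subseteq\kappa B$ and $\norm c=1$. With $O(1+\log(\kappa/\eps)/\log M)$ calls to $\mathtt{Localize}$, we can find $z\in K$ such that $\ip cz\le\min_{x\in K}\ip cx+\eps$ with probability at least $2/3$.
\end{lem}

\begin{proof}
Let $f=\ip c\cdot$, let $x^*$ be a minimizer, and let $K_\tau=\{x\in K:f(x)\le\tau\}$. We maintain a level $\tau$ and an ellipsoid $z+E\subseteq K_\tau$ with center $z$, starting from $B$ and $\tau=\kappa$. Put
\[
D=\max(1,\norm{x^*-z}_E),\qquad\Delta=\tau-f(x^*),
\]
where $\norm\cdot_E$ is the norm with unit ball $E$. Initially $D\le\kappa$ and $\Delta\le2\kappa$.

In each stage, change coordinates so that $z+E=B$. In these coordinates $f$ is affine and $\norm{\nabla f}\le\Delta$. Call $\mathtt{Localize}$ on $L=K_\tau\cap MB$ and the direction of $\nabla f$. Then make one of two moves, chosen by an independent coin.

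\emph{Recenter} (probability $19/20$). Replace $z+E$ by the first output $x_t+E_t$, if there is one. The new value of $D$ is always at most $M^5(D+M)\le M^7D$. Suppose the call succeeds and $D>M$. Both $0$ and $y=Mx^*/D$ lie in $L$, and
\[
x^*-x_t=\tfrac DM(y-x_t)-(\tfrac DM-1)(0-x_t).
\]
By Lemma~\ref{lem:loc}(1), the new value is then at most $D/\sqrt M$.

\emph{Descend} (probability $1/20$). Let $\hat x$ be the output center with the least value of $f$, or $0$ if there is none. Replace the ellipsoid by $(1-\frac1M)\hat x+\frac1MB$ and the level by $(1-\frac1M)f(\hat x)+\frac\tau M$. The invariant is preserved, $\Delta$ does not increase, and the new value of $D$ is at most $M(D+M)\le M^3D$. If the call succeeds and $D\le M$, call the stage \emph{productive}. Then $x^*\in L$, and by Lemma~\ref{lem:loc}(2) the new value of $\Delta$ is at most $2\Delta/M\le\Delta/\sqrt M$.

After $k=\lceil2\log_M(2\kappa/\eps)\rceil$ productive stages we have $f(z)-f(x^*)\le\Delta\le\eps$, and this persists. Until then, consider the nonnegative potential
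\[
\Xi=\log_MD+200\,(k-\text{number of productive stages}).
\]
If $D>M$, its expected change in a stage is at most $\frac3{20}+\frac{19}{20}(-\frac{0.99}2+0.07)<-\frac15$. If $D\le M$, it is at most $7-200\cdot\frac{0.99}{20}<-\frac15$. By optional stopping, the expected number of stages needed is at most $5(\log_M\kappa+200k)$. We run three times this many and output $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Assume $x_0=0$, $r=1$ and $f(0)=0$. With $2n$ evaluations, compute $v=\max_if(\pm e_i)$. Then $0\le v\le\max_Kf-\min_Kf$, and $f\le v$ on $B/\sqrt n$. For $x\in K$, convexity on the segment from $x$ to $-x/(\kappa\sqrt n)$ gives $f(x)\ge-\kappa\sqrt n\,v$. If $v=0$, output $0$. Otherwise let
\[
K'=\{(x,t):x\in K,\ f(x)/v\le t\le3\}.
\]
This body lies between the balls of radii $1/\sqrt n$ and $4\kappa\sqrt n$ around $(0,2)$. A membership query to it costs one query to each given oracle. Minimizing $t$ over $K'$ to additive error $\eps$ gives an $\eps$-solution in $K$. By Lemma~\ref{lem:linear} in dimension $n+1$, this takes $O(\log(n\Lambda)/\log n)$ calls to $\mathtt{Localize}$. Lemmas~\ref{lem:loc} and \ref{lem:poly} give the two bounds.
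\end{proof}

\subsection{Optimization to Low Accuracy}

For small $\Lambda$ it is better to use the subgradient method with quantized gradients, as in \cite{QSGD}.

\begin{thm}\label{thm:low}
For linear $f$, an $\eps$-solution can be found with probability $2/3$ using $O(n\Lambda^2)$ queries.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:upper} we may assume $\Lambda\le n$. Let $x_0=0$, $r=1$ and $f=\ip c\cdot$ with $\norm c=1$. For a minimizer $x^*$ and $y=(1-\eps)x^*$, the ball $B(y,\eps)$ consists of $\eps$-solutions in $K$.

Start at $x_1=0$. If $x_t\in K$, take $g=c$; otherwise take $g$ from Lemma~\ref{lem:thr} with $p=x_t$. Rescale $g$ by Lemma~\ref{lem:scale} so that $1\le\norm g\le2$. Unless $x_t$ is an $\eps$-solution in $K$, we have $\ip g{y-x_t}\le-\eps/2$. Round each coordinate of $g$ at spacing $1/\sqrt n$, walking from $0$. This costs $O(n)$ queries and gives an unbiased estimate $\tilde g$ with $\norm{\tilde g}\le3$. The probability that one of the two lemmas fails, or that a threshold is answered wrongly, is $O(1/M)$ per step.

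Let $x_{t+1}$ be the projection of $x_t-\eps\tilde g/18$ onto $\kappa B$. With exact answers, $\norm{x_t-y}^2$ drops by at least $\eps^2/18-\eps^2/36$ in expectation, so a solution is reached in at most $36\Lambda^2$ expected steps. Output the best feasible iterate among the first $\lceil400\Lambda^2\rceil$.
\end{proof}

\section{Lower Bounds for Optimization from Membership}\label{sec:lower}

In this section, we prove Theorem~\ref{thm:lower}. The hard body has $m$ hidden constraints, and an approximate optimum reveals the average of their normals. It is closely related to the function used by Kerger \cite{Ker} against deterministic algorithms with an evaluation oracle. As in \cite{RV,Vem}, we record the first constraint violated by each query, which partitions the inputs into product sets. A direct count of these sets loses a factor of $\log n$. Section~\ref{sec:patterns} provides the tool for removing this loss.

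\subsection{The Hard Bodies}

Write $n=d+m+1$ with $1\le m\le d$, and write points as $(x,w,t)\in\R^d\times\R^m\times\R$. Let $A$ have independent rows $a_1,\dots,a_m$, uniform in $d^{-1/2}[-1,1]^d$. Let $\bar a$ and $\bar w$ be the averages of the $a_j$ and of the $w_j$. For $b\in[0,1]$, let $K(A,b)$ consist of the points of $\kappa B$ with $-1\le t\le4$ and
\begin{equation}\label{eq:hard}
t-\ip{a_j}x+b\norm x-w_j+\bar w\le3\qquad(j=1,\dots,m).
\end{equation}
The left sides are convex and $3$-Lipschitz and vanish at the origin, so $B\subseteq K(A,b)\subseteq\kappa B$. The objective is $f=-t$.

Suppose $P=P_1\times\dots\times P_m$ is a set of matrices of probability $p>0$. Given $A\in P$, the rows are independent and uniform on the $P_j$. By Fact~\ref{fact:bc} and the AM--GM inequality, $\sum_ja_j$ then has density at most $(ed/4m)^{d/2}p^{-1/m}$. The unit ball has volume at most $(2\pi e/d)^{d/2}$. So for every $v$ and $\rho$,
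\begin{equation}\label{eq:small}
\Pr\big[A\in P,\ \norm{\bar a-v}\le\rho\big]\le(4\rho\sqrt m)^d\,p^{1-1/m}.
\end{equation}

There is a constant $C_2\ge1$ with $\Pr[\norm A>C_2]\le0.01$ \cite[Thm.~4.4.5]{Ver}. Set
\[
\gamma=40C_2/\Lambda,\qquad\zeta=\gamma\sqrt m.
\]
We will choose $m$ so that $\zeta$ is at most a small absolute constant $\zeta_0$. Call $A$ \emph{typical} if $\norm A\le C_2$ and $\norm{\bar a}\ge\gamma$. By \eqref{eq:small} with $p=1$, this has probability at least $0.98$. For typical $A$, let $b(A)$ be the multiple of $\gamma$ with $\gamma\le\norm{\bar a}-b(A)<2\gamma$. Since $\norm{\bar a}\le C_2/\sqrt m$, it takes at most $C_2/\zeta$ values.

\begin{lem}\label{lem:reveal}
Let $A$ be typical and $b=b(A)$. If $(x,w,t)$ is an $\eps$-solution for $K(A,b)$, then $x\ne0$ and $\big\|\bar a-bx/\norm x\big\|^2\le4C_2\zeta/m$.
\end{lem}

\begin{proof}
Let $x'$ have the direction of $\bar a$ and length $\kappa/(4C_2)$. The point $(x',-Ax',3+10\eps)$ has norm at most $\kappa/2+4\le\kappa$. It satisfies \eqref{eq:hard}, because $\ip{\bar a}{x'}-b\norm{x'}\ge\gamma\norm{x'}=10\eps$. As $f$ varies by at most $5$ on the body, an $\eps$-solution has $t\ge3+5\eps$. It violates \eqref{eq:hard} by at most $3\eps$, so averaging over $j$ gives $\ip{\bar a}x>b\norm x$. Hence the squared distance in question is at most $\norm{\bar a}^2-b^2\le4\gamma\norm{\bar a}\le4C_2\zeta/m$.
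\end{proof}

By fixing the random choices of the algorithm in Theorem~\ref{thm:lower}, we get a deterministic algorithm such that, with probability at least $0.6$, the matrix $A$ is typical and the algorithm succeeds on $K(A,b(A))$. We may assume it makes exactly $T$ queries.

For each possible $b$ and \emph{every} $A$, run this algorithm on $K(A,b)$. Let $S_j$ be the set of indices of queries whose first violated constraint in \eqref{eq:hard} is the $j$th. The tuple $(S_1,\dots,S_m)$ determines all the queries, answers and the output. A \emph{$b$-part} is the set of matrices with a given tuple. It is a product set, since with the queries fixed the tuple restricts each row separately.

\begin{lem}\label{lem:parts}
Suppose that for each $b$ we mark at most $\mathcal N$ of the $b$-parts, and that the probability that $A$ is typical and lies in an unmarked $b(A)$-part is at most $0.1$. Then $\ln\mathcal N\ge\frac14md\ln(1/\zeta)$.
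\end{lem}

\begin{proof}
By Lemma~\ref{lem:reveal} and \eqref{eq:small}, a $b$-part of probability $p$ contributes at most $(64C_2\zeta)^{d/2}p^{1-1/m}$ to the success probability. The $b$-parts are disjoint, so the marked ones have $\sum p^{1-1/m}\le\mathcal N^{1/m}$ by H\"older's inequality. Summing over $b$ gives $\frac12\le(C_2/\zeta)(64C_2\zeta)^{d/2}\mathcal N^{1/m}$. The claim follows for $d\ge8$ and small $\zeta_0$.
\end{proof}

\subsection{Patterns of Small Depth}\label{sec:patterns}

A polynomial number of halfspaces in $\R^d$ can have $d^{\Omega(d)}$ patterns of depth $O(d)$. We show that all but a few of them occupy very little volume in total. The first lemma combines random sampling in the style of Clarkson and Shor \cite{CS}, the use of outer normals as in Nazarov's bound on Gaussian perimeter \cite{Naz}, and Maurey's empirical method. We use repeatedly that in any dimension $d'\le d$, a ball of radius $\sqrt d$ has volume between $1$ and $C^d$.

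\begin{lem}\label{lem:corner}
Consider at most $d^3$ halfspaces in $\R^{d'}$, where $1\le k\le d'\le d$ and $d\ge3$, and let $0<h,\omega\le1$. Let $G$ be the set of $a\in\sqrt d\,B$ that are within distance $h$ of each of some $k$ bounding hyperplanes whose unit normals span a parallelepiped of $k$-volume at least $\omega^k$. Then
\[
\int_G2^{-\mathrm{depth}(a)}\,da\le(C\ln d)^d\,(\sqrt h/\omega)^k.
\]
\end{lem}

\begin{proof}
Write the halfspaces as $\ip{u_i}a\le b_i$ with $\norm{u_i}=1$. Keep each index independently with probability $1/2$. Let $P$ be the polyhedron given by $\ip{u_i}a\le b_i+h$ for the kept $i$. Let $G'$ be the set of $a\in G\cap P$ for which the $k$ hyperplanes can be chosen among the kept ones. Each $a\in G$ lies in $G'$ with probability at least $2^{-k-\mathrm{depth}(a)}$. So it suffices to prove the stated bound for the volume of $G'$, for every outcome.

Let $\Pi$ be the nearest point map onto $P$. Fix $a\in G'$, with normals $u_1,\dots,u_k$, and let $v=\sum_{i\le k}t_iu_i$ with $t_i\in[0,1]$. For $p=\Pi(a+v)$ we have $\ip{a+v-p}{a-p}\le0$, and so
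\[
\norm{a-p}^2\le\ip v{p-a}\le2hk.
\]
Let $y=a+v+v'$, where $v'$ is orthogonal to $u_1,\dots,u_k$ and $\norm{v'}\le\sqrt{hd}$. Since $\Pi$ is $1$-Lipschitz,
\begin{equation}\label{eq:pair}
\norm{a-\Pi(y)}\le3\sqrt{hd}.
\end{equation}
These points $y$ fill a volume of at least $\omega^kh^{(d'-k)/2}$. They lie in $\mathcal R=d\cdot\mathrm{conv}(\{0\}\cup\{u_i\}_i)+2\sqrt d\,B$, where $i$ ranges over all the halfspaces.

By independent sampling, each point of this convex hull is within $1/\sqrt j$ of an average of $j$ of its generators. Taking $j=\lceil d/\ln d\rceil$, we cover $\mathcal R$ by $(d^3+1)^j\le C^d$ balls of radius $3\sqrt{d\ln d}$. So $\mathcal R$ has volume at most $(C\ln d)^d$. For each $y$, the points $a$ satisfying \eqref{eq:pair} have volume at most $C^dh^{d'/2}$. Measuring in two ways the pairs $(a,y)\in G'\times\mathcal R$ that satisfy \eqref{eq:pair} gives the bound.
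\end{proof}

\begin{lem}\label{lem:list}
For each $\beta\in(0,1)$ there is $c_\beta\in(0,1)$ such that the following holds for all large $d$. For any list of at most $d^3$ halfspaces in $\R^d$, there is a set of at most $d^{\beta d}$ patterns, called \emph{common}, such that for $a$ uniform in $[-1,1]^d$,
\[
\E\big[2^{-\mathrm{depth}(a)}\,\mathbf 1\{\text{the pattern of $a$ is not common}\}\big]\le d^{-c_\beta d}.
\]
\end{lem}

\begin{proof}
Let $\eta=\beta/11$, $\omega=d^{-\eta/4}$ and $J=\lceil16/\eta\rceil$. For $j=0,\dots,J$, set
\[
h_j=d^{-\eta}\omega^{J-j},\qquad\bar k_j=\eta d\,(1+20/\eta)^{j-J}.
\]
Then $h_0\le d^{-4}$ and $\bar k_0=\Omega_\beta(d)$.

Given $a$, we select bounding hyperplanes greedily. Let $W$ be the span of the normals selected so far. At level $j=0,\dots,J$ in turn, as long as some hyperplane with normal outside $W$ meets the flat $a+W^\perp$ within distance $h_j$ of $a$, select the first such hyperplane and update $W$. Let $k_j$ be the total number selected by the end of level $j$. Call $a$ \emph{regular} if $k_j\le\bar k_j$ for all $j$. The common patterns are those of regular points of the cube.

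\emph{Counting the common patterns.} Fix the selected set of a regular point $a$, in one of at most $d^{4\eta d}$ ways. This fixes $W$, with $\dim W\le\eta d$. Add to $a$ a Gaussian vector in $W^\perp$ with standard deviation $d^{-2\eta}$ per coordinate. Within $a+W^\perp$, each hyperplane with normal outside $W$ is more than $d^{-\eta}$ from $a$. So with probability at least $1/2$, the pattern is unchanged and the point stays in $2\sqrt d\,B$. The Gaussian density is at most $d^{2\eta d}$. Hence the points of $2\sqrt d\,B$ with this pattern project to a set of volume at least $\frac12d^{-2\eta d}$ in $W^\perp$. By Fact~\ref{fact:pat}, a point of $W^\perp$ lies in at most $d^{4\eta d}$ such projections. So there are at most $C^dd^{10\eta d}\le d^{\beta d}$ common patterns.

\emph{The other points.} Suppose $a$ is not regular, and let $j$ be the first level with $k_j>\bar k_j$. We bound the integral of $2^{-\mathrm{depth}}$ over such $a\in\sqrt d\,B$, separately for each $j$.

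If $j=0$, fix the first $k=\lceil\bar k_0\rceil$ selected hyperplanes $\ip{u_i}\cdot=b_i$, in one of at most $d^{3k}$ ways. Let $u_i^\perp$ be the Gram--Schmidt vectors of their normals. Selection means that $|\ip{u_i}a-b_i|\le h_0\norm{u_i^\perp}$. This confines the projection of $a$ onto the span of the $u_i$ to a set of volume $(2h_0)^k$. The total is at most $C^d(2/d)^k$.

If $j\ge1$, fix the set selected before level $j$, in one of at most $d^{4\bar k_{j-1}}$ ways, and let $W$ be its span. Restrict the halfspaces with normals outside $W$ to a translate $F$ of $W^\perp$, and suppose $a\in F$. Consider the first $k=\lceil\bar k_j-\bar k_{j-1}\rceil$ hyperplanes selected at level $j$. Let $u_i$ be their unit normals in $F$, and $s_i$ their distances from $a$ in $F$. They were not selected earlier, so
\[
h_{j-1}<s_i\le h_j\norm{u_i^\perp}.
\]
Thus $s_i\le h_j$ and $\prod_i\norm{u_i^\perp}\ge\omega^k$. Apply Lemma~\ref{lem:corner} in $F$ and integrate over the translates $F$. Since $\sqrt{h_j}/\omega\le d^{-\eta/4}$ and $k\ge20\bar k_{j-1}/\eta$, the total is at most
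\[
(C\ln d)^d\,d^{\,4\bar k_{j-1}-\eta k/4}\le(C\ln d)^d\,d^{-\bar k_{j-1}}.
\]
Each of the $J+1$ contributions is $d^{-\Omega_\beta(d)}$, as required.
\end{proof}

\subsection{Counting the Parts}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For (2), take $m=\min(\lfloor\frac{n-1}2\rfloor,\lfloor(\zeta_0/\gamma)^2\rfloor)$ and mark all parts. There are at most $(m+1)^T$ for each $b$, so Lemma~\ref{lem:parts} gives $T\ln(m+1)\ge\frac14md\ln(1/\zeta)$. If the first term attains the minimum, then $\ln(1/\zeta)=\Omega(\log(1+\Lambda^2/n))$. Otherwise $md=\Omega(n\Lambda^2)$. In both cases (2) follows.

For (1), take $m=\lfloor\frac{n-1}2\rfloor$ and assume $\theta\le1$. We distinguish two cases.

\emph{Case 1: $\Lambda\ge n^{10}$.} Then $1/\zeta\ge\Lambda^{4/5}$. Write $T=\tau md$; by (2), $T\ge d$. The $T$ answers fix the queries, and for a fixed query each constraint \eqref{eq:hard} is a halfspace condition on one row (or does not depend on it). A part is determined by the answers and the patterns of the $m$ rows. By Fact~\ref{fact:pat} there are at most $2^T(eT/d)^{md}$ parts. Lemma~\ref{lem:parts} gives
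\[
\tau\ln2+\ln(e\tau m)\ge\tfrac15\ln\Lambda.
\]
Since $\ln(e\tau)\le\tau$ and $\ln m\le\frac1{10}\ln\Lambda$, we get $\tau\ge\frac1{20}\ln\Lambda$.

\emph{Case 2: $n^{1/2+\theta}\le\Lambda\le n^{10}$.} Then $1/\zeta\ge d^{4\theta/5}$ for large $n$. Let $\beta=\theta/40$, and suppose for contradiction that $T\le\frac14c_\beta\beta\,md\ln d$. In particular $T\le d^3$.

Fix $b$ and a string of $T$ answers, and hence a sequence of queries. For every $A$, define $S_1,\dots,S_m$ with respect to these queries. Then $S_j$ is the pattern of $a_j$ for the halfspaces of the queries outside $S_1\cup\dots\cup S_{j-1}$. This list of halfspaces depends only on earlier rows. Call row $j$ \emph{rare} if $S_j$ is not a common pattern for this list, in the sense of Lemma~\ref{lem:list} after scaling by $\sqrt d$. (Conditions that do not depend on the row can be ignored here.)

For a fixed set $I$ of $\lceil\beta m\rceil$ rows, exposing the rows in order gives
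\[
\E\prod_{j\in I}2^{-|S_j|}\mathbf 1\{j\text{ is rare}\}\le d^{-c_\beta\beta md}.
\]
Since $\sum_j|S_j|\le T$, all rows of $I$ are rare with probability at most $2^Td^{-c_\beta\beta md}$. Take a union bound over $I$, the answers and $b$. The probability that the actual run has at least $\beta m$ rare rows is at most
\[
n^{10}\,2^m\,4^T\,d^{-c_\beta\beta md}\le0.1.
\]

Mark the parts with fewer than $\beta m$ rare rows. To specify one, give the answers, the set of rare rows, and then $S_1,\dots,S_m$ in order. A rare row has at most $d^{4d}$ possible patterns by Fact~\ref{fact:pat}, and any other row has at most $d^{\beta d}$. So for each $b$ we have marked at most
\[
2^T\,2^m\,d^{4\beta md}\,d^{\beta md}\le d^{6\beta md}
\]
parts. Lemma~\ref{lem:parts} requires $6\beta\ge\theta/5$, which is false. Hence $T=\Omega_\theta(n^2\log n)=\Omega_\theta(n^2\log\Lambda)$.
\end{proof}

\begin{thebibliography}{99}\small
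\bibitem{QSGD} D. Alistarh, D. Grubic, J. Li, R. Tomioka and M. Vojnovic. QSGD: Communication-efficient SGD via gradient quantization and encoding. In \emph{NeurIPS}, 2017.
\bibitem{AGGW} J. van Apeldoorn, A. Gily\'en, S. Gribling and R. de Wolf. Convex optimization using quantum oracles. \emph{Quantum}, 4:220, 2020.
\bibitem{Ball} K. Ball. An elementary introduction to modern convex geometry. In \emph{Flavors of Geometry}. Cambridge University Press, 1997.
\bibitem{BV} D. Bertsimas and S. Vempala. Solving convex programs by random walks. \emph{J. ACM}, 51(4):540--556, 2004.
\bibitem{BC} S. G. Bobkov and G. P. Chistyakov. Bounds on the maximum of the density for sums of independent random variables. \emph{J. Math. Sci.}, 199(2):100--106, 2014.
\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas and B.-H. Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. AMS, 2014.
\bibitem{CS} K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.}, 4:387--421, 1989.
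\bibitem{GM} E. N. Gilbert and E. F. Moore. Variable-length binary encodings. \emph{Bell System Tech. J.}, 38:933--967, 1959.
\bibitem{GLS} M. Gr\"otschel, L. Lov\'asz and A. Schrijver. \emph{Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.
\bibitem{KV} A. T. Kalai and S. Vempala. Simulated annealing for convex optimization. \emph{Math. Oper. Res.}, 31(2):253--266, 2006.
\bibitem{KLS} R. Kannan, L. Lov\'asz and M. Simonovits. Isoperimetric problems for convex bodies and a localization lemma. \emph{Discrete Comput. Geom.}, 13:541--559, 1995.
\bibitem{Ker} P. Kerger. Closing the oracle-complexity gap in derivative-free convex optimization: A near-quadratic lower bound from exact function values. arXiv:2607.13335, 2026.
\bibitem{LSV} Y. T. Lee, A. Sidford and S. S. Vempala. Efficient convex optimization with membership oracles. arXiv:1706.07357, 2017.
\bibitem{LV06} L. Lov\'asz and S. Vempala. Fast algorithms for logconcave functions: Sampling, rounding, integration and optimization. In \emph{FOCS}, 2006.
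\bibitem{LV07} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms}, 30(3):307--358, 2007.
\bibitem{Mat} J. Matou\v sek. \emph{Lectures on Discrete Geometry}. Springer, 2002.
\bibitem{Naz} F. Nazarov. On the maximal perimeter of a convex set in $\R^n$ with respect to a Gaussian measure. In \emph{Geometric Aspects of Functional Analysis}. Springer, 2003.
\bibitem{Pro} V. Yu. Protasov. Algorithms for approximate calculation of the minimum of a convex function from its values. \emph{Math. Notes}, 59(1):69--74, 1996.
\bibitem{RV} L. Rademacher and S. Vempala. Dispersion of mass and the complexity of randomized geometric algorithms. \emph{Adv. Math.}, 219(3):1037--1069, 2008.
\bibitem{Vem} S. S. Vempala. A nearly quadratic lower bound for linear optimization over convex bodies in the membership oracle model. arXiv:2609.30215, 2026.
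\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{ZZQL} H. Zhang, C. Zhang, Z. Qi and Z. Lin. Near-optimal lower bounds for randomized algorithms in exact value zeroth-order convex optimization. arXiv:2607.16558, 2026.
\end{thebibliography}

\end{document}
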